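\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\sN}{\mathsf N}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\re}{Re}

\title{The sound front of a random FPUT lattice for all time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Fermi-Pasta-Ulam-Tsingou lattice with independent, identically distributed masses, keeping the data and the disorder fixed and letting $t\to\infty$. For potentials with no cubic term, such as the $\beta$-potential, we prove that almost surely every solution with finitely supported data of small energy $E$ has two sound fronts which are Gaussians of width $t^{1/2}$ and height $t^{-1/2}$, up to a uniform error $O(E^{3/2}t^{-1/2})$. For general potentials, including the $\alpha$-potential, and without any smallness, we prove that the second moment of a bounded wave packet with nonzero momentum is not $o(t^{3/2})$. The main tool is a multiscale inequality which turns random backscattering into dissipation at the front.
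\end{abstract}
\maketitle

\section{Introduction}

We study the Fermi-Pasta-Ulam-Tsingou (FPUT) lattice with variable masses,
\begin{equation}\label{FPUT}
\dot q_j=p_{j+1}-p_j,\qquad m_j\dot p_j=V'(q_j)-V'(q_{j-1}),\qquad j\in\Z .
\end{equation}
The unknown $q_j(t)$ is the stretch of the $j$th spring and $p_j(t)$ is the velocity of the $j$th particle. The potential is normalized by $V(0)=V'(0)=0$ and $V''(0)=1$. The two classical choices are the $\alpha$-potential $q^2/2+q^3/3$ and the $\beta$-potential $q^2/2+\beta q^4/4$.

Our question is what eventually happens to a pulse when the masses are independent random variables. The closest earlier results are these.
\begin{itemize}
\item For constant or periodic masses, long waves follow Korteweg-de Vries (KdV) equations on long but finite time intervals \cite{SW,GMWZ}. Lattices with constant masses also carry solitary waves, which never attenuate \cite{FW}.
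\item For i.i.d.\ masses, McGinnis and Wright \cite{MW1} justified the wave equation in the linear lattice. In \cite{MW2} they justified KdV for specially correlated masses. They also observed numerically that i.i.d.\ masses attenuate the pulse, and asked for a rigorous description of this. A formal attenuation law for solitary waves in weak disorder is derived in \cite{HMWW}.
\item In linear layered media, a transmitted pulse is randomly delayed and smoothed by a Gaussian. This is the O'Doherty-Anstey theory \cite{OA}, which is a theorem in scaling limits \cite{FGPS}. An asymptotic analysis of weakly nonlinear pulses is given in \cite{FGN}.
\item In the random harmonic chain, the second moment of the energy was predicted to grow like $t^{3/2}$ after a kick \cite{DK}; see \cite{LSA} for its tails and for anharmonic simulations. Rigorous transport bounds are known for related linear operators \cite{JSS,LWZ}. For pinned nonlinear chains there are bounds for all time in the opposite direction, which limit how fast the maximum can decay \cite{DGHH}.
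\end{itemize}

The approximation theorems in this list end at a time set by a small parameter. We fix the solution and let $t\to\infty$. The difficulty is that most of the energy stays behind the front. Its amplitude is not known to decay, its motion may be chaotic, and it radiates for all time. We have to describe the front while knowing nothing about this bulk beyond conservation of energy.

Our assumptions are as follows.

\begin{hypothesis}\label{H1}
The masses $m_j=1+z_j$ are i.i.d., with mean $1$, variance $\sigma^2>0$ and compact support in $(0,\infty)$.
\end{hypothesis}

\begin{hypothesis}\label{H2}
$V\in C^4$ and $V'''(0)=0$.
\end{hypothesis}

The disorder need not be weak, and the law may be discrete. Define the travel time $\tau_j$ and the heat kernel $H_t$ by
\[
\tau_0=0,\quad \tau_{j+1}-\tau_j=s_j:=1+\frac{z_j}2,\qquad
H_t(y)=\frac{e^{-y^2/4\nu t}}{\sqrt{4\pi\nu t}},\quad \nu=\frac{\sigma^2}8 .
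\]
For finitely supported initial data $(q^0,p^0)$ put
\[
E=\sum_j\big((q_j^0)^2+(p_j^0)^2\big),\qquad M_\pm=\frac12\sum_j\big(m_jp_j^0\mp q^0_j\big).
\]
In brief, our main result is that there is a deterministic $E_0>0$ such that, almost surely, every solution with $E\le E_0$ satisfies
\begin{equation}\label{brief}
\big(q_j(t),p_j(t)\big)=(-1,1)\,M_+H_t(t-\tau_j)+O\big(E^{3/2}t^{-1/2}\big)
\end{equation}
for all large $t$, uniformly on $\tau_j\ge t-R\sqrt t$, for each fixed $R$. The same holds for the left-moving front. The precise statement is Theorem \ref{main}. We know of no earlier result that gives a sharp attenuation law, valid for all time, in a nonlinear lattice with i.i.d.\ coefficients.

\begin{remark}
A single kick of size $\varepsilon$ has $|M_\pm|\asymp\varepsilon$ and $E=\varepsilon^2$, so the error in \eqref{brief} is $O(\varepsilon^2)$ relative to the height of the front. Long waves of amplitude $\varepsilon$ and length $1/\varepsilon$ typically have $|M_+|\asymp1$ and $E\asymp\varepsilon$. In both cases $\varepsilon$ is fixed and the amplitude of the front is comparable to $t^{-1/2}$ forever.
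\end{remark}

Hypothesis \ref{H2} excludes the $\alpha$-potential used in \cite{MW2}, and we do not prove an attenuation law for it. Our second result, Theorem \ref{spread}, does cover it. For any $V\in C^3$, almost surely, every solution that has finitely supported data and nonzero momentum, and stays bounded in $\ell^2$, satisfies
\[
\limsup_{t\to\infty}\ t^{-3/2}\sum_jj^2\big(q_j^2+p_j^2\big)>0 .
\]
So no nonlinearity can slow the spreading below the rate predicted for the harmonic chain.

The proof of \eqref{brief} follows the energy flux through an exponential weight that moves with the front. Backscattered energy falls behind, so it acts as dissipation. We show that this dissipation controls a quarter of a derivative of the solution, which is just enough to control the nonlinearity by Sobolev's inequality. There are two obstacles. Rare stretches of the lattice, of every length, transmit energy faster than sound, and we remove them by a multiscale redistribution of the flux. The nonlinearity also loses a derivative, and we recover it through an exact cancellation.

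Several ingredients are borrowed. Moving weights and energy monotonicity are standard in soliton stability \cite{FP,Miz}. Recovering an undamped component from a damped one is the idea of Shizuta and Kawashima \cite{SK}. The hierarchy of good blocks follows the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}. The transfer matrix expansions are of the type used in \cite{MI,PF}.

Section \ref{prelim} sets up the weighted transforms. Section \ref{slab} treats scattering by a finite slab, and Section \ref{fluxsec} derives the flux inequality. Section \ref{est} contains the nonlinear estimates. We state and prove the main theorem in Section \ref{mainsec} and the spreading theorem in Section \ref{gen}. Section \ref{open} lists open problems.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}
Unless we say otherwise, $c$, $C$ and the constants in $O(\cdot)$ depend only on $V$ and the law of the masses. Thresholds such as ``for $\ell$ large'' may also depend on the data and the realization. Intervals are intervals of integers.

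Through Section \ref{mainsec} we assume both hypotheses and $0<E\le E_0$, with $E_0$ small. The sum of $e_j=m_jp_j^2/2+V(q_j)$ is conserved, so the solution is global and $\|(q,p)(t)\|_{\ell^2}^2\le CE$. Put
\[
f_j=V'(q_j),\qquad N_j=q_j-f_j,\qquad u_j=(f_{j-1},p_j).
\]
Then $N_j=\mathfrak n(f_j)$, where $\mathfrak n(0)=0$ and $|\mathfrak n'(f)|\le Cf^2$.

There are only countably many translations of the lattice. Each shifts $\tau_j$ by a constant, which changes $H_t(t-\tau_j)$ by $O(1/t)$. We may therefore assume that the data are supported in $j\le-2$.

\subsection{Truncation}
Gr\"onwall's inequality gives
\begin{equation}\label{speed}
\|e^{|j|}(q,p)(t)\|_{\ell^2}\le C_*e^{C_0t},
\end{equation}
where $C_*$ depends on the data. Given a large $X$, replace $V$ by $q^2/2$ at the sites $|j|>X$. The truncated solution obeys the same bounds. After enlarging $C_0$, a second use of Gr\"onwall's inequality shows that it differs from the true solution by at most $C_*e^{C_0t-X}$ in $\ell^2$. Through Section \ref{est} we work with the truncated solution, so $N_j=0$ for $|j|>X$.

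\subsection{Weighted transforms}
A \emph{scale} is a power of three $\ell\ge\sqrt X$. To a scale we attach
\[
a=1/\ell,\qquad \la=a+i\om,\qquad w_j(t)=e^{a(\tau_j-t)},\qquad \om_c=\ell^{-2/3},
\]
and the power of two $Y\in[4\ell^2,8\ell^2)$. Let $U_j=(U_j^1,U_j^2)$, $\sff_j$ and $\sN_j$ be the Fourier transforms in time of $w_ju_j$, $w_jf_j$ and $w_jN_j$, extended by zero to $t<0$. Then \eqref{FPUT} becomes
\begin{equation}\label{rec}
U_{j+1}=e^{as_j}T_j(\la)U_j+F_j,\qquad
T_j(\la)=\begin{pmatrix}1&\la m_j\\ \la&1+\la^2m_j\end{pmatrix},
\end{equation}
with
\begin{equation}\label{source}
F_j=e^{as_j}(0,\la\sN_j)-e^{a\tau_{j+1}}\big(m_jp_j^0,\ q_j^0+\la m_jp_j^0\big).
\end{equation}
For $j\ge0$ the data term vanishes and $\sff_j=U_j^1+\la m_jU_j^2=e^{-as_j}U^1_{j+1}$. For these $j$ define the left-moving component, the flux, the energy and the nonlinear work by
\begin{gather*}
G_j=U_j^1+U_j^2,\qquad \Phi_j=-\re\big(U^1_j\overline{U_j^2}\big),\\
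\se_j=\tfrac12\big(m_j|U_j^2|^2+|\sff_j|^2\big),\qquad P_j=e^{2as_j}\re\big(\la\sN_j\overline{\sff_j}\big).
\end{gather*}
Direct computation gives
\begin{equation}\label{balance}
|U_j|^2=|G_j|^2+2\Phi_j,\qquad \Phi_{j+1}=e^{2as_j}(\Phi_j-2a\se_j)-P_j .
\end{equation}
For $j>X$ the sequence $e^{-2a\tau_j}\Phi_j$ decreases to $0$. In particular $\Phi_Y\ge0$. Another consequence is that, for $0\le i<j$,
\begin{equation}\label{short}
\Big|\Phi_j-\Phi_i+\sum_{i\le k<j}P_k\Big|\le Ca\sum_{i\le k\le j}|U_k|^2 .
\end{equation}

\section{Scattering by a random slab}\label{slab}

This section is about the linear recursion \eqref{rec} on a finite interval $I$.

\subsection{Reflection coefficients}
For small $\la$ define $\kappa$ and $\epsilon$ by $\la=2\sinh(\kappa/2)$ and $\epsilon=\tanh(\kappa/2)$. Then $\kappa=\la+O(|\la|^3)$, $\epsilon=\la/2+O(|\la|^3)$ and $a/2\le\re\kappa\le2a$. Write vectors of $\C^2$ as $r(-e^{\kappa/2},1)+l(e^{-\kappa/2},1)$. In these coordinates $\psi_{j+1}=T_j\psi_j$ reads
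\begin{equation}\label{rl}
r_{j+1}=e^{-\kappa}\big(r_j-\epsilon z_j(r_j+l_j)\big),\qquad
l_{j+1}=e^{\kappa}\big(l_j+\epsilon z_j(r_j+l_j)\big).
\end{equation}
Let $\psi^+$ be a nonzero solution with $l=0$ at the last site of $I$, and $\psi^-$ one with $r=0$ at the first site. Put $\Gamma_j=l_j^+/r_j^+$, $\Gamma_j'=r_j^-/l_j^-$ and $\gamma_j=e^{-2\kappa}\Gamma_{j+1}$. Then
\begin{equation}\label{ric}
\Gamma_j=\gamma_j-\frac{\epsilon z_j(1+\gamma_j)^2}{1+\epsilon z_j(1+\gamma_j)},\qquad
\frac{r^+_{j+1}}{r^+_j}=\frac{e^{-\kappa}}{1+\epsilon z_j(1+\gamma_j)} .
\end{equation}
The same formulas hold with $(\gamma_j,\Gamma_j,r^+_{j+1}/r^+_j)$ replaced by $(\Gamma'_j,e^{2\kappa}\Gamma'_{j+1},l^-_j/l^-_{j+1})$.

\begin{lemma}\label{riccati}
Let $\mu$ be small, let $I$ have $n$ sites, and suppose that $\Delta:=\mu^{0.99}\min(n,\ell)^{1/2}\le\mu^{0.1}$. There is an event, determined by the masses in $I$ and of probability at most $C(n/\mu)^Ce^{-c\mu^{-0.01}}$, outside of which the following hold for all $i<j$ in $I$ and all $\om$ with $\mu/4\le|\la|\le8\mu$:
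\begin{gather}
\max_I(|\Gamma|+|\Gamma'|)\le C\Delta,\qquad \Big|\sum_{i\le k<j}z_k\Big|\le\mu^{-0.01}\sqrt{j-i},\label{R1}\\
\log\frac{r_j^+}{r_i^+},\ \log\frac{l_i^-}{l_j^-}=-\la(\tau_j-\tau_i)+\nu\la^2(j-i)+O\big(\Delta+\Delta\mu^2(j-i)\big),\label{R2}\\
\Gamma_i-e^{-2\kappa(j-i)}\Gamma_j=-\epsilon\sum_{i\le k<j}e^{-2\kappa(k-i)}z_k+O(\Delta^2).\label{R3}
\end{gather}
\end{lemma}

\begin{proof}
We treat $\psi^+$; the proof for $\psi^-$ is the same. First fix $\om$. As long as $|\gamma_k|\le1$, \eqref{ric} gives
\begin{align*}
\Gamma_i-e^{-2\kappa(j-i)}\Gamma_j&=-\sum_{i\le k<j}e^{-2\kappa(k-i)}\big[\epsilon z_k+\epsilon z_k(2\gamma_k+\gamma_k^2)+O(\mu^2)\big],\\
\log\frac{r^+_{k+1}}{r^+_k}&=-\la s_k+\nu\la^2-\epsilon z_k\gamma_k+\frac{\la^2}8(z_k^2-\sigma^2)+O(\mu^2|\gamma_k|+\mu^3).
\end{align*}
Put $\Delta_0=\mu^{0.005}\Delta$. Run the recursion from right to left, and replace $\gamma_k$ by $0$ once $|\Gamma|$ has exceeded $C'\Delta_0$. Since $\gamma_k$ depends only on $z_{k+1},z_{k+2},\dots$, the terms with a factor $z_k$ or $z_k^2-\sigma^2$ are bounded martingale differences.

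By Azuma's inequality, each of their sums is at most $\mu^{-0.005}$ times the $\ell^2$ norm of the bounds on its increments, except with probability $Ce^{-c\mu^{-0.01}}$. Also $\sum_{0\le k<n}|e^{-2\kappa k}|\le C\min(n,\ell)$. So the three sums in the first formula are $O(\Delta_0)$, $O(C'\Delta_0^2)$ and $O(\Delta_0^2)$. Take $j$ to be the last site. If $C'$ is large and $\mu$ is small, backward induction shows that the replacement never takes place. This proves \eqref{R1} and \eqref{R3}. The martingales in the second formula sum to $O(\Delta\mu\sqrt{j-i})$, which gives \eqref{R2}.

It remains to make this uniform in $\om$. We have $\partial\Gamma_i/\partial\Gamma_j=(r_j^+/r_i^+)^2$, which is bounded while \eqref{R2} holds. Hence, while the bounds hold with doubled constants, $\partial_\om\Gamma_i=O(n)$ and every quantity in the lemma has $\om$-derivative $O(n^2)$. By continuity it suffices to have the bounds on a grid of spacing $\mu^3n^{-2}$. A union bound finishes the proof.
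\end{proof}

Suppose that \eqref{R1} and \eqref{R2} hold and that $n\le C\ell^2$. By variation of constants, any solution of \eqref{rec} on $I$, with any source $F$, has the form
\begin{equation}\label{voc}
U_j=e^{a\tau_j}(\alpha_+\psi_j^++\alpha_-\psi^-_j)+U_j^F .
\end{equation}
Here $\alpha_+r^+$ is the $r$-coordinate of $e^{-a\tau}U$ at the first site, and $\alpha_-l^-$ is its $l$-coordinate at the last site. If $e^{-a\tau_{k+1}}F_k$ has coordinates $(F^r_k,F^l_k)$, then $F_k$ contributes to $e^{-a\tau_j}U_j^F$ the term
\begin{equation}\label{green}
\frac{F^r_k-\Gamma'_{k+1}F^l_k}{1-\Gamma_{k+1}\Gamma'_{k+1}}\,\frac{\psi_j^+}{r^+_{k+1}}\quad(k<j),\qquad
-\frac{F^l_k-\Gamma_{k+1}F^r_k}{1-\Gamma_{k+1}\Gamma'_{k+1}}\,\frac{\psi_j^-}{l^-_{k+1}}\quad(k\ge j).
\end{equation}
Since $\re\la^2=a^2-\om^2$ and $a^2n\le C$, \eqref{R2} yields
\begin{equation}\label{greenbound}
|U_j^F|\le C\sum_ke^{-c\om^2|j-k|}|F_k| .
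\end{equation}

\subsection{Small frequencies: regular blocks}
For a power of two $b$, put $\mu_b=b^{-3/2}$ and let $n_b$ be the power of two in $[\mu_b^{-1.55},2\mu_b^{-1.55})$. The next lemma says that a wave cannot cross a slab without producing a left-moving component, and that this component costs energy.

\begin{lemma}\label{regular}
Let $b$ be large, with $\mu:=\mu_b\ge\om_c/3$. With probability at least $1-e^{-b^c}$, an interval $B$ of length $n_b$ is \emph{$b$-regular}. This means that the following hold whenever $\mu/4\le|\la|\le8\mu$.
\begin{enumerate}
\item[(a)] Every solution of \eqref{rec} on $B$, with any source, satisfies
\[
\mu^{1/2}\sum_B|U_j|^2\le C\sum_B|G_j|^2+Cn_b\Big(\sum_B|F_j|\Big)^2 .
\]
\item[(b)] If $F_j=e^{as_j}(0,\la\sN_j)$, then on each subinterval $B'$ of length $b$,
\[
\sum_{B'}(\se_j-s_j\Phi_j)\ge\frac14\sum_{B'}|G_j|^2-C\mu^{0.6}\sum_{B'}\big(|U_j|^2+|\sN_j|^2\big).
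\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{riccati} on $B$, where $\Delta\le C\mu^{0.215}$. Put $L=\lceil\mu^{-3/2}\rceil\le C\ell$ and $Z_j=\sum_{0\le k<L}e^{-2\kappa k}z_{j+k}$. Then $\Ex|Z_j|^2\ge cL$ and $\Ex|Z_j|^4\le CL^2$. By the Paley-Zygmund inequality, $|Z_j|\ge c\sqrt L$ with probability at least $c$. The $Z_j$ in one residue class modulo $L$ are independent, and $n_b/L\ge c\mu^{-0.05}$. Hoeffding's inequality and a grid in $\om$ therefore show, with the stated probability, that for each $\om$ we have $|Z_j|\ge c\sqrt L$ for at least $cn_b$ sites $j$ with $j,j+L\in B$.

(a) By \eqref{voc} and \eqref{greenbound} we may assume $F=0$. Let $l_j$ be the $l$-coordinate of $\alpha_+\psi^+_j+\alpha_-\psi^-_j$. With $t_+=r^+_{j+L}/r_j^+$ and $t_-=l_j^-/l^-_{j+L}$, we can eliminate $\alpha_-$:
\[
l_j-t_-l_{j+L}=\alpha_+r_j^+\big(\Gamma_j-t_+t_-\Gamma_{j+L}\big).
\]
By \eqref{R1} and \eqref{R2}, $t_\pm=e^{-\kappa L}(1+O(\Delta))$. By \eqref{R3}, the last bracket is then $-\epsilon Z_j+O(\Delta^2)$. It has modulus at least $c\mu^{1/4}$ at $cn_b$ sites. Also $\mu^2n_b\le1$, so by \eqref{R2} the numbers $R_j=e^{a\tau_j}|\alpha_+r_j^+|$ are comparable to each other on $B$. Hence
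\[
\mu^{1/2}\sum_BR_j^2\le C\sum_Be^{2a\tau_j}|l_j|^2 .
\]
Finally, $|U_j|\le C(R_j+e^{a\tau_j}|l_j|)$ and $e^{a\tau_j}|l_j|\le|G_j|+C\mu|U_j|$. This proves (a).

(b) Put $Q_j=\re(U_j^2\overline{G_j})$. Since $\sff_j=U_j^1+O(\mu|U_j|)$,
\[
\se_j-s_j\Phi_j=\tfrac12|G_j|^2+\tfrac12z_jQ_j+O(\mu|U_j|^2).
\]
By \eqref{rec}, $|Q_{j+1}-Q_j|\le C\mu(|U_j|^2+|\sN_j|^2)$. Let $\bar z$ be the mean of $z$ on $B'$. By \eqref{R1}, $|\bar z|\le\mu^{-0.01}b^{-1/2}$ and the partial sums of $z_j-\bar z$ are at most $2\mu^{-0.01}b^{1/2}$. Summation by parts gives
\[
\Big|\sum_{B'}z_jQ_j\Big|\le\mu^{-0.01}b^{-1/2}\sum_{B'}|U_j||G_j|+C\mu^{0.99}b^{1/2}\sum_{B'}\big(|U_j|^2+|\sN_j|^2\big).
\]
Since $b=\mu^{-2/3}$, Young's inequality gives (b).
\end{proof}

\subsection{Frequencies of order one: opaque blocks}
For $\la=i\om$, conjugation by $\operatorname{diag}(1,i)$ puts $T_j$ in $SL_2(\R)$. These matrices are conjugate to the transfer matrices of the Anderson model with potential $\om^2m_j$. Their Lyapunov exponent $\mathcal L(\om)$ is positive for $\om\ne0$ by Furstenberg's theorem \cite{Fu}, and continuous there by \cite{FK}.

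Near zero, $\mathcal L(\om)\ge\nu\om^2-C|\om|^3$ \cite{MI,PF}. We recall the argument. A solution of \eqref{rl} with zero flux has $v_j=l_j/r_j$ of modulus one. For $k=1,2$ we have $\Ex v_{j+1}^k=e^{2k\kappa}\Ex v_j^k+O(\om^2)$, so the Ces\`aro means of $\Ex v_j^k$ are $O(|\om|)$. The bound now follows from
\[
\Ex\log|r_{j+1}/r_j|=\nu\om^2\re\Ex(1+v_j)^2+O(|\om|^3).
\]
Thus $\mathcal L(\om)\ge c\om^2$ on any fixed interval $|\om|\le\Omega$. We choose $\Omega$ in the proof of Proposition \ref{flux}; it depends only on the support of the masses.

Let $L_0$ be a large power of two, and put
\[
L_{k+1}=L_k^{16},\qquad \om_0=L_0^{-3/2}.
\]
We fix $L_0$ in the proof of Proposition \ref{onescale}. Until then $C$ and $c$ do not depend on $L_0$, and $C_1$ denotes constants that do.

\begin{lemma}\label{opaque}
With probability at least $1-L_1^{-100}$, an interval $B$ of length $L_1$ is \emph{opaque}. This means that for $\ell\ge C_1$ and $\om_0\le|\om|\le\Omega$, every solution of \eqref{rec} on $B$ with $F_j=e^{as_j}(0,\la\sN_j)$ satisfies
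\[
\sum_B|\Phi_j|\le CL_1^{-1}\sum_B|U_j|^2+C_1\sum_B|\sN_j|^2 .
\]
\end{lemma}

\begin{proof}
Let $T$ be a product of $n=\lceil\om_0^{-3}\rceil$ consecutive matrices $T_j(i\om)$. By subadditivity $\Ex\log\|T\|\ge n\mathcal L(\om)\ge c/\om_0$. Also $0\le\log\|T\|\le Cn$. So $\|T\|\ge2L_1^2$ with probability at least $c\om_0^2$. The interval $B$ contains at least $\om_0^{-7}$ disjoint such products, and all of them fail this bound with probability at most $e^{-c\om_0^{-5}}$. A grid of $e^{Cn}$ frequencies suffices to approximate $T$ within $1$. Thus, with the stated probability, for each $\om$ some product $T$ inside $B$ has $\|T\|\ge L_1^2$.

The flux is invariant under $SL_2(\R)$. By the singular value decomposition, the flux of a vector $v$ is at most $|v||Tv|/\|T\|$ in modulus. So a solution of $\psi_{j+1}=T_j(i\om)\psi_j$ has constant flux of modulus at most $L_1^{-2}\max_B|\psi|^2$. Choose $\psi$ equal to $U$ at the first site of $B$. Then $|U_j-\psi_j|\le C_1(a\max_B|U|+\max_B|\sN|)$, and the lemma follows.
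\end{proof}

\section{Derivation of the flux inequality}\label{fluxsec}

Lemmas \ref{regular} and \ref{opaque} fail on a set of positive density, and the front meets arbitrarily long exceptional stretches. We deal with them here.

\subsection{Good blocks and typical scales}
A \emph{block} of length $n$ is an interval $[in,(i+1)n)$. All our lengths are powers of two, so blocks are nested. Divide the frequencies $0<|\om|<\om_0$ into the shells
\[
\Sigma_b=\{\mu_b\le|\om|<2^{3/2}\mu_b\},\qquad b>L_0\text{ a power of two}.
\]
We only use shells that meet $\{|\om|\ge\om_c\}$. For these, $b\le\ell^{1/2}$ and $n_b\le\ell^{1.1}$. We say that $b$ has \emph{level} $k$ if $L_{k-1}<b\le L_k$. Let $K$ be the first index with $L_K\ge\ell^{1/40}$, so that $L_K\le\ell^{0.4}$.

A block of length $L_1$ is \emph{good} if it is opaque. For $2\le k\le K$, a block of length $L_k$ is good if both of the following hold:
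\begin{itemize}
\item at most $19$ of its subblocks of length $L_{k-1}$ are bad;
\item for every $b$ of level $k-1$, all its subblocks of length $n_b$ are $b$-regular.
\end{itemize}
By independence, the probability $\pi_k$ of being bad satisfies
\[
\pi_k\le(L_k\pi_{k-1})^{20}+L_k^2e^{-L_{k-2}^c}.
\]
By induction $\pi_k\le L_k^{-100}$ if $L_0$ is large.

Fix $C_2$ so that $Y'=C_2\ell^2$ satisfies $\min(-\tau_{-Y'},\tau_{Y'}-2\tau_Y)\ge2\ell^2$ for every realization. A scale $\ell$ is \emph{typical} if:
\begin{enumerate}
\item[(T1)] all blocks of length $L_K$ in $[0,Y)$ are good;
\item[(T2)] for each $b$ of level at least $K$, all blocks of length $n_b$ in $[0,Y)$ are $b$-regular;
\item[(T3)] the conclusions of Lemma \ref{riccati} hold on $[-Y',Y']$ for all dyadic $\mu\in[a,2\om_c]$.
\end{enumerate}
In (T2) we have $b>\ell^{1/640}$, and in (T3) we have $\Delta\le C\mu^{0.24}$. So a scale fails to be typical with probability $O(\ell^{-1/2})$. By the Borel-Cantelli lemma, almost surely all large powers of three are typical. This event involves neither the data nor $X$. From now on $\ell$ is large and typical.

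\subsection{Moving the flux out of the bad blocks}
We define weights $\theta^k_j$ on $[0,Y)$. Put $\theta^k=1$ for $k\ge K$. For $k=K-1,\dots,1$, consider a block $B$ of length $L_{k+1}$. If $\theta^{k+1}=0$ on $B$, put $\theta^k=0$ there. Otherwise $B$ is good. In that case put $\theta^k=0$ on its bad subblocks of length $L_k$. On the rest of $B$ let $\theta^k$ be the constant for which
\[
\sum_B\theta_j^ks_j=\sum_B\theta_j^{k+1}s_j .
\]
Thus $\theta^k$ is constant on blocks of length $L_k$, and its values lie in $\{0\}\cup[1,1+CL_k^{-15}]$. The partial sums of $(\theta^k-\theta^{k+1})s$ are $O(L_k)$. Hence $\xi_j^k=\sum_{0\le i<j}(\theta^k_i-1)s_i$ satisfies
\begin{equation}\label{xi}
|\xi^k_j|\le C\ell^{1/40},\qquad |\xi_j^k-\xi^1_j|\le CL_{k-1}.
\end{equation}

Let $b_*$ be the power of two in $[\ell^{1/2},2\ell^{1/2})$, and call the blocks of length $b_*$ \emph{cells}. Every $\xi^k$ vanishes at multiples of $b_*$.

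For $\om\in\Sigma_b$ with $b$ of level $k$, put $\cO(\om)=\{j:\theta_j^{k+1}>0\}$. This set is a union of $b$-regular blocks. For $|\om|\ge\om_0$ put $\cO(\om)=\emptyset$. Finally define
\[
g(\om)=\min(1,|\om|^{1/2}),\qquad
\mathcal G_I(\om)=\sum_{j\in I}|G_j|^2+\sum_{j\in I\setminus\cO(\om)}|U_j|^2 .
\]

\begin{proposition}\label{flux}
There are numbers $\beta_j\in[0,2]$, independent of $\om$, with the following property. For every $|\om|\ge\om_c$ and every union of cells $I=[x_1,x_2)\subset[0,Y)$,
\[
\Phi_{x_2}+ca\,\mathcal G_I\le\Phi_{x_1}+Ca|U_{x_1}|^2+a\sum_I\big(\eta g|U_j|^2+C_1|\sN_j|^2\big)-\sum_I\beta_jP_j ,
\]
where $\eta=C\om_0^{0.1}$.
\end{proposition}

The point is that $\beta_j$ does not depend on $\om$. This allows the last term to cancel after integration.

\begin{proof}
By \eqref{balance},
\[
\Phi_j-\Phi_{j+1}=P_j+2a(\se_j-s_j\Phi_j)+O\big(a^2(\se_j+|\Phi_j|)\big).
\]
For any $k$, summation by parts gives $\sum_I(\theta^k_j-1)s_j\Phi_j=\sum_I\xi^k_{j+1}(\Phi_j-\Phi_{j+1})$. Combining these with \eqref{xi},
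\begin{equation}\label{sbp}
\begin{split}
\Phi_{x_1}-\Phi_{x_2}={}&\sum_I(1+2a\xi^k_{j+1})P_j+2a\sum_I(\se_j-\theta_j^ks_j\Phi_j)\\
&+O(a^2\ell^{1/40})\sum_I(\se_j+|\Phi_j|).
\end{split}
\end{equation}
Put $\beta_j=1+2a\xi^1_{j+1}$. There are three cases.

Suppose $|\om|\ge\Omega$, and take $k=1$. From $\la m_jU_j^2=\sff_j-U_j^1$ and $U_j^1=e^{as_{j-1}}\sff_{j-1}$ we get
\[
\Omega\sum_I|\Phi_j|+\sum_I|U_j|^2\le C\Big(\sum_I\se_j+|U_{x_1}|^2\Big).
\]
If $\Omega$ is a large constant, \eqref{sbp} gives the claim.

Suppose $\om_0\le|\om|\le\Omega$, and again take $k=1$. Here $\se_j\asymp|U_j|^2$, and $\{\theta^1>0\}$ is a union of opaque blocks. Lemma \ref{opaque} gives
\[
\sum_I(\se_j-\theta_j^1s_j\Phi_j)\ge c\sum_I|U_j|^2-C_1\sum_I|\sN_j|^2,
\]
and the claim follows.

Suppose $\om\in\Sigma_b$. Let $k$ be the level of $b$ and put $\mu=\mu_b$. Again $\se_j\asymp|U_j|^2$. Write
\[
\se_j-\theta^k_js_j\Phi_j=\theta_j^k(\se_j-s_j\Phi_j)+(1-\theta_j^k)\se_j .
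\]
On $\{\theta^k=0\}$, which contains the complement of $\cO(\om)$, this is at least $c|U_j|^2$. The set $\{\theta^k>0\}$ is a union of blocks of length $b$. Each lies in a $b$-regular block, and $\theta^k$ is constant on each. On them we use Lemma \ref{regular}(b) and $\theta^k-1\le CL_k^{-15}\le C\mu^{0.6}$. We obtain
\[
\sum_I(\se_j-\theta^k_js_j\Phi_j)\ge c\,\mathcal G_I-C\mu^{0.6}\sum_I\big(|U_j|^2+|\sN_j|^2\big).
\]
Since $L_{k-1}<\mu^{-2/3}$, replacing $\xi^k$ by $\xi^1$ in \eqref{sbp} costs at most
\[
Ca\mu^{1/3}\sum_I|\sN_j||U_j|\le Ca\sum_I\big(\mu^{2/3}|U_j|^2+|\sN_j|^2\big).
\]
Finally $a\ell^{1/40}\le\mu^{0.6}\le\om_0^{0.1}g(\om)$. This completes the proof.
\end{proof}

\section{Estimates on the front}\label{est}

Let $h(\om)=h_0(\om/\om_c)$, where $h_0$ is smooth and even, $0\le h_0\le1$, $h_0=0$ on $[-1,1]$ and $h_0=1$ outside $[-2,2]$. Write $\|U_j\|_h^2=\int h^2|U_j|^2\,d\om$ and $\Phi_j^h=\int h^2\Phi_j\,d\om$. For $x\ge0$ define
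\begin{align*}
S(x)&=\sum_{x\le j\le X}\int_0^\infty w_j|f_j|^3\,dt,&
D(x)&=\sum_{x\le j<Y}\int h^2g|U_j|^2\,d\om,\\
\cA(x)&=\sup_{t\ge0}\,\sup_I\|wu(t)\|_{\ell^2(I)},&
\rho(x)&=\min\big(1,(\ell^{4/3}/x)^{2/3}\big).
\end{align*}
In $\cA(x)$, $I$ runs over the intervals in $[x,2\ell^2]$ of length at most $\ell$. In $S(0)$ we extend the sum to all $|j|\le X$. The goal of this section is the following bound on the nonlinear source.

\begin{proposition}\label{key}
If $E_0$ is small and $X$ is large, then at every scale $\ell$,
\[
S(x)\le CE^{3/2}\ell\rho(x)^2\qquad\text{for all }x\ge0 .
\]
\end{proposition}

We argue by downward induction on the scale. In Sections \ref{lowsec} and \ref{highsec} we assume, at one scale, that
\begin{equation}\label{ind}
S(x)\le\zeta\ell\rho(x)^2\quad\text{for all }x\ge0,
\end{equation}
with $\zeta\le1$, and we put $A^2=E+\zeta^2$.

\subsection{Low frequencies}\label{lowsec}
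Let $|\om|\le2\om_c$ and $0\le j\le Y$. Apply \eqref{voc} on $[-Y',Y']$, which (T3) permits. At the endpoints, $|e^{-a\tau}U|\le C\ell\sqrt E$. By \eqref{R2} and the choice of $Y'$, the homogeneous terms are at most $e^{-\ell}$. Thus
\begin{equation}\label{duh}
|U_j-U_j^F|\le e^{-\ell}.
\end{equation}

Let $d$ be the $\ell^1$ norm of the data, and let $x\le j$. In \eqref{greenbound} we use $|\sN_k|\le\|w_kN_k\|_{L^1}$ and split the sum at $k=x/2$. This gives
\begin{equation}\label{lowpt}
|U_j|\le C(\zeta\ell|\la|+d)e^{-c\om^2x}+C\zeta\ell|\la|\rho(x)^2+Ce^{-\ell}.
\end{equation}
The quantity $|\la|(\sum_{x\le j\le Y}|U_j|^2)^{1/2}$ obeys the same bound. This follows from Minkowski's inequality and $\sum_{0\le j\le Y}e^{-c\om^2|j-k|}\le C|\la|^{-2}$.

Put $\om_x=\min(\om_c,x^{-1/2})$. Then $\rho(x)=(\om_x/\om_c)^{4/3}\ge c\ell^{-4/9}$ and $\om_x\ge ca$. Integrating the two bounds gives, for $\ell$ large,
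\begin{align}
\int_{|\om|\le2\om_c}|U_j|^2\,d\om&\le C\big(\zeta^2\ell^2\om_x^3+d^2\om_x+\zeta^2\rho(x)^4\big)\le CA^2\rho(x)^2,\label{low1}\\
\int_{|\om|\le2\om_c}|\la|^{1/2}\sum_{x\le j\le Y}|U_j|^2\,d\om&\le C\big(\zeta^2\ell^2\om_x^{3/2}+d^2\ell^{1/2}+\zeta^2\ell\rho(x)^4\big)\le CA^2\ell\rho(x).\label{low2}
\end{align}

\subsection{High frequencies}\label{highsec}
Lemma \ref{regular}(a) is quadratic in the source, which is too costly here. Localizing in time gives a bound that is linear in the source. Let $\chi_b(\om)=\chi(|\om|/\mu_b)$, where $\chi$ is smooth, equals $1$ on $[1,3]$ and is supported in $[1/2,4]$.

\begin{lemma}\label{window}
If $B\subset[x,Y)$ is a $b$-regular block and $\mu=\mu_b$, then
\[
\mu^{1/2}\sum_B\|\chi_bU_j\|_h^2\le C\sum_B\|\chi_bG_j\|_h^2+C\mu^{0.05}\cA(x)\sum_B\|w_jN_j\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Write $n=n_b$. If $B$ does not meet $[0,X]$ there is no source, and Lemma \ref{regular}(a) gives the result. So assume that $B\subset[x,2\ell^2]$.

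Let $v_j(t)$ have Fourier transform $h\chi_bU_j$. The multipliers $h\chi_b$ and $\mu^{-1}\la h\chi_b$ have kernels that are uniformly bounded in $L^1$. Hence $v_{j+1}=e^{as_j}T_j(a+\partial_t)v_j+y_j$, with
\[
\|y_j\|_{L^1}\le C\mu\|w_jN_j\|_{L^1},\qquad
\sup_t\sum_B|v_j(t)|^2\le C(1+n/\ell)\cA(x)^2\le C\mu^{-0.05}\cA(x)^2 .
\]

Fix a real Schwartz function $\varphi$ with $\|\varphi\|_{L^2}=1$ and Fourier support in $[-1,1]$. Put
\[
\varphi_{t_0}(t)=W^{-1/2}\varphi\big((t-t_0)/W\big),\qquad W=C'n\mu^{-1/4}.
\]
Then $\varphi_{t_0}v$ solves the same recursion, with source $\varphi_{t_0}y_j+e^{as_j}[\varphi_{t_0},T_j(a+\partial_t)]v_j$. Its spectrum lies in $\{\mu/4\le|\la|\le8\mu\}$. Integrate Lemma \ref{regular}(a) over this set, and bound the Fourier transform of $\varphi_{t_0}y_j$ by its $L^1$ norm. We find
\[
\mathsf x(t_0):=\mu^{1/2}\sum_B\|\varphi_{t_0}v_j\|_{L^2}^2\le\mathsf y(t_0)+Cn\mu\,\mathsf z(t_0)^2,
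\]
where $\mathsf z(t_0)=\sum_B\|\varphi_{t_0}y_j\|_{L^1}$ and
\[
\int\mathsf y\,dt_0\le C\sum_B\|\chi_bG_j\|_h^2+Cn^2W^{-2}\sum_B\|v_j\|_{L^2}^2 .
\]
We also know that $\mathsf x\le C\mu^{0.45}\cA(x)^2$. The minimum of two numbers is at most their geometric mean, so
\[
\mathsf x\le\mathsf y+C\mu^{0.225}\cA(x)\sqrt{n\mu}\;\mathsf z .
\]
Now integrate in $t_0$, using $\int\mathsf z\,dt_0\le CW^{1/2}\mu\sum_B\|w_jN_j\|_{L^1}$. The term with $n^2W^{-2}$ is absorbed if $C'$ is large. The coefficient of the source is $\mu^{0.225}\sqrt{n\mu W}\,\mu\le C\mu^{0.05}$.
\end{proof}

\begin{proposition}\label{onescale}
Assume \eqref{ind}. For $x\ge0$ and every interval $I\subset[x,Y)$ of length at most $4\ell$,
\[
\cA(x)\le CA\rho(x),\qquad D(x)+\sum_I\|U_j\|_h^2\le CA^2\ell\rho(x)^3 .
\]
\end{proposition}

\begin{proof}
Put $A_1=A+\sup_x\cA(x)/\rho(x)$, which is finite, and $J=A^2+A_1\zeta$.

\emph{Step 1: the nonlinear work.} Let $j\ge x$. By Plancherel's theorem, $\int P_j\,d\om$ is a bounded multiple of
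\[
\int_0^\infty w_j^2\dot N_jf_j\,dt=2a\int_0^\infty w_j^2\int_0^{f_j}v\,\mathfrak n'(v)\,dv\,dt .
\]
This is the exact cancellation. The right side is at most $Ca\cA(x)\int w_j|f_j|^3\,dt$ in modulus. Next, by \eqref{low1} and $\om_c^{3/2}=a$,
\[
\int(1-h^2)|P_j|\,d\om\le C\om_c\|w_jN_j\|_{L^1}\int_{|\om|\le2\om_c}|\sff_j|\,d\om\le CaA\rho(x)\|w_jN_j\|_{L^1}.
\]
Also $|w_jN_j|\le CE\cA(x)$. We take $E_0$ so small that $C_1E_0\le1$. Then \eqref{ind} gives
\begin{equation}\label{work}
\sum_{j\ge x}\Big(\Big|\int h^2P_j\,d\om\Big|+C_1a\|\sN_j\|_h^2\Big)\le CA_1\zeta\rho(x)^3 .
\end{equation}

\emph{Step 2: the dissipation.} Let $\mathcal I(x_1)=\Phi^h_{x_1}+Ca\|U_{x_1}\|_h^2$ be the incoming term in Proposition \ref{flux}. Integrating that proposition against $h^2$ gives, for multiples $x_1<x_2$ of $b_*$,
\begin{equation}\label{intflux}
\Phi^h_{x_2}+ca\int h^2\mathcal G_{[x_1,x_2)}\,d\om\le\mathcal I(x_1)+a\eta D(x_1)+CA_1\zeta\rho(x_1)^3 .
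\end{equation}
Take $x_2=Y$ and recall that $\Phi_Y\ge0$. The part of $D(x)$ with $j\notin\cO(\om)$ is bounded by $\int h^2\mathcal G$. For the rest, sum Lemma \ref{window} over the blocks of $\cO$ that meet $[x,Y)$ and over the shells. The $\chi_b$ have bounded overlap and $\sum_b\mu_b^{0.05}\le C$. So, if $x_1=x=0$ or $x_1\le x-\ell^{1.1}$,
\begin{equation}\label{Drec}
D(x)\le C\ell\,\mathcal I(x_1)+C\eta D(x_1)+CA_1\zeta\ell\rho(x_1)^3 .
\end{equation}
We now fix $L_0$ so that $C\eta\le1/16$.

At the origin, $\frac d{dt}\sum_{j\ge0}e_j=-f_{-1}p_0$. Therefore
\[
\int\Phi_0\,d\om=4\pi a\int_0^\infty e^{-2at}\sum_{j\ge0}e_j\,dt\le CE .
\]
Also $a\|U_0\|_h^2\le CE$. Together with \eqref{low1} this gives $\mathcal I(0)\le CA^2$, and so $D(0)\le CJ\ell$.

If $B$ is the cell starting at $x_1$, then \eqref{short} and \eqref{work} give
\begin{equation}\label{cell}
|\Phi_j^h-\Phi^h_{x_1}|\le Ca\sum_B\|U_k\|_h^2+CA_1\zeta\rho(x_1)^3\qquad(j\in B).
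\end{equation}
Averaging over $j$ shows that $\mathcal I(x_1)\le Cb_*^{-1}\sum_B\|U_k\|_h^2+CA_1\zeta\rho(x_1)^3$.

Now let $C'\ell^{4/3}\le x<Y$, with $C'$ large. Since $g\ge\ell^{-1/3}$ on the support of $h$, some cell in $[x/2,3x/4]$ has
\begin{equation}\label{restart}
\mathcal I(x_1)\le C\ell^{1/3}x^{-1}D(x/2)+CA_1\zeta\rho(x)^3 .
\end{equation}
Then \eqref{Drec} gives $D(x)\le\frac18D(x/2)+CA_1\zeta\ell\rho(x)^3$. We have $\rho(x/2)^3\le4\rho(x)^3$, and $\rho(x)\ge c$ for $x\le C'\ell^{4/3}$. By induction,
\[
D(x)\le CJ\ell\rho(x)^3\qquad\text{for all }x\ge0 .
\]

\emph{Step 3: the local energy.} Use \eqref{intflux} with $x_1$ as in \eqref{restart}, or with $x_1=0$ if $x<C'\ell^{4/3}$. It gives $\Phi^h_{x_2}\le CJ\rho(x)^3$ at each multiple $x_2\ge x_1$ of $b_*$. It also gives $\sum_{x_1\le j<Y}\|G_j\|_h^2\le CJ\ell\rho(x)^3$. Sum the identity $\|U_j\|_h^2=\|G_j\|_h^2+2\Phi_j^h$ over the cells that meet $I$, and apply \eqref{cell}. Since $ab_*$ is small, we obtain
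\[
\sum_I\|U_j\|_h^2\le CJ\ell\rho(x)^3 .
\]
Adding \eqref{low1} gives $\sum_I\int w_j^2|u_j|^2\,dt\le CJ\ell\rho(x)^2$.

Let $\phi_j$ be a cutoff with increments $O(1/\ell)$, supported in the interior of such an interval $I$. From $\dot e_j=f_jp_{j+1}-f_{j-1}p_j$ we get
\[
\Big|\frac d{dt}\sum_j\phi_jw_j^2e_j\Big|\le\frac C\ell\sum_Iw_j^2|u_j|^2 .
\]
The sum on the left tends to $0$ as $t\to\infty$, so it is always at most $CJ\rho(x)^2$. On the sites $j\le C\ell$ we simply use $w_j\le C$ and conservation of energy. It follows that $\cA(x)^2\le CJ\rho(x)^2$ for all $x$. Hence $A_1^2\le C(A^2+A_1\zeta)$, so that $A_1\le CA$ and $J\le CA^2$.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition \ref{key}]
If $X$ is large, all scales are large and typical. For $\ell\ge X$ we have $w_j\le Ce^{-at}$ on $|j|\le X$, and $\rho=1$ on $[0,X]$. So \eqref{ind} holds with $\zeta=CE^{3/2}$.

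Suppose that \eqref{ind} holds at scale $3\ell$ with $\zeta\le\sqrt E$. Use primes for quantities at that scale. Since $w=(w')^3$, the number $S(x)$ is the cube of an $L^3$ norm of $v=w'f$. The sites $j\le12\ell$ contribute at most $CE^{3/2}\ell$, by conservation of energy. Cover the remaining sites of $[x,X]$ by cutoffs $\phi$ with increments $O(1/\ell)$, bounded overlap, and supports of length $3\ell$ in $[x/2,X+3\ell]$.

By H\"older's inequality and the Sobolev embedding $\dot H^{1/4}(\Z)\subset\ell^4$,
\[
\int\|\phi v\|_{\ell^3}^3\,dt\le C\cA'(x/2)\int\|\phi v\|^2_{\dot H^{1/4}}\,dt
\le C\cA'(x/2)\int\|\phi\sff'\|^2_{\dot H^{1/4}}\,d\om .
\]
The equation for $p$ gives $|\sff'_j-\sff'_{j-1}|\le C\min(1,|\la'|)(|U'_j|+|U'_{j+1}|)$. Also $1/\ell\le3|\la'|$. Interpolating between $\ell^2$ and $\dot H^1$, we bound $\|\phi\sff'\|^2_{\dot H^{1/4}}$ by $C\min(1,|\la'|)^{1/2}\sum|U_j'|^2$, where the sum is over the support of $\phi$ and its neighbors. Now sum over $\phi$ and use \eqref{low2} and Proposition \ref{onescale}. The remaining sites contribute at most
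\[
C\sqrt E\,\rho'(x/2)\cdot E\ell\rho'(x/2)\le CE^{3/2}\ell\rho(x)^2 .
\]
So \eqref{ind} holds at scale $\ell$ with $\zeta=CE^{3/2}$. The constant does not depend on the scale, and $CE^{3/2}\le\sqrt E$ if $E_0$ is small.
\end{proof}

\subsection{The front far from the origin}
Call a bound \emph{late} if, for each fixed $\varepsilon>0$, it holds at all scales with $\ell^2\le X/\varepsilon$, on the sites $\varepsilon X\le j\le2X$. Its constant may depend on $\varepsilon$ and the data, and we write $\lesssim$ for such bounds. In proving one late bound we are free to use others on a larger set of sites, or at scale $3\ell$. On late sites $\rho\lesssim\ell^{-4/9}$, so \eqref{lowpt} gives
\begin{equation}\label{lowsup}
\int_{|\om|\le2\om_c}|U_j|\,d\om\lesssim\ell^{-1}.
\end{equation}
Let $u_j^h(t)$ be the function with Fourier transform $hU_j$.

\begin{lemma}\label{late}
The late bound $\sup_t|u_j^h(t)|\lesssim\ell^{-3/2}\log\ell$ holds.
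\end{lemma}

\begin{proof}
\emph{Step 1: a first bound on the amplitude.} Apply the multiplier $h$ to $wq$, $wp$ and $wN$, and call the results $q^h$, $p^h$ and $N^h$. Up to terms of relative size $O(a)$, the pair $(q^h,p^h)$ solves the linear lattice equations forced by a difference of $N^h$. Let $\phi$ be a cutoff in a late interval $I$, as in the proof of Proposition \ref{onescale}. Then $\mathcal E=\sum_j\phi_j^2\big(m_j(p^h_j)^2+(q^h_j)^2\big)$ satisfies
\[
|\dot{\mathcal E}|\le\frac C\ell\|(q^h,p^h)\|^2_{\ell^2(I)}+C\sqrt{\mathcal E}\,\|N^h\|_{\ell^2(I)} .
\]
Proposition \ref{onescale} at scale $3\ell$ gives $\sup_t\|wN\|_{\ell^2(I)}\lesssim\ell^{-4/3}$, and the same bound follows for $N^h$. Then Propositions \ref{key} and \ref{onescale} give $\int\|(q^h,p^h)\|^2_{\ell^2(I)}\,dt\lesssim\ell^{-1/3}$. On any time interval of length $W\le\ell$ we conclude that
\[
\sup\mathcal E\lesssim W^{-1}\ell^{-1/3}+W^2\ell^{-8/3}.
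\]
Take $W=\ell^{7/9}$ and use \eqref{lowsup}. This proves the late bound
\begin{equation}\label{amp}
|w_ju_j|\lesssim\ell^{-\alpha}
\end{equation}
with $\alpha=5/9$.

\emph{Step 2: a linear estimate.} Fix $|\om|\ge\om_c$ and put $D_\om(x)=g\sum_{x\le j<Y}|U_j|^2$. We repeat the derivation of \eqref{Drec} and \eqref{restart} at this one frequency, with three changes.
\begin{itemize}
\item In place of the cancellation we use $\ell|P_j|\le\eta g|U_{j+1}|^2+C\ell^2g^{-1}|\la\sN_j|^2$.
\item In place of Lemma \ref{window} we use Lemma \ref{regular}(a) and the Cauchy-Schwarz inequality. Here $n_b^2\le C\ell^2/g$. Also $|\sN_j|^2\le\ell^2|\la\sN_j|^2$.
\item We choose the cell in $[x-\ell^{3/2},x-\frac12\ell^{3/2}]$.
\end{itemize}
If $L_0$ was chosen large enough, the result is
\[
D_\om(x)\le\tfrac12D_\om(x-\ell^{3/2})+C\ell^2g^{-1}\sum_{j\ge x-\ell^{3/2}}|\la\sN_j|^2 .
\]
Iterate this $\lfloor\ell^{1/4}\rfloor$ times, multiply by $g$, and integrate in $\om$. Let $\|\cdot\|$ be the norm of $L^2(dt;\ell^2)$ on late sites. Since $\la\sN_j$ is the transform of $w_j\dot N_j$, we obtain
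\begin{equation}\label{res}
\int_{|\om|\ge\om_c}\min(1,|\om|)\sum_{j\text{ late}}|U_j|^2\,d\om\lesssim\ell^2\|w\dot N\|^2+\ell^{-10}.
\end{equation}
For $|\om|\ge1$ the equations give $|\la U_j|\le C(|U_{j-1}|+|U_j|+|U_{j+1}|+|\la\sN_{j-1}|)$. So \eqref{res} remains true with $|\la|^2$ in place of $\min(1,|\om|)$. The Cauchy-Schwarz inequality, applied separately on $|\om|\le1$ and $|\om|\ge1$, now gives
\begin{equation}\label{suph}
\sup_t|u_j^h|\lesssim\big(\ell\|w\dot N\|+\ell^{-5}\big)\log\ell .
\end{equation}

For $|\om|\le\om_c$ we use \eqref{duh} and \eqref{greenbound}. Sources that are not late contribute $\lesssim\ell^{-1/2}$ to $\|w\dot u\|$, as in \eqref{lowpt}. On late sources, Young's inequality bounds the map $F\mapsto\la U^F$ on $\ell^2$ by $C/|\la|\le C\ell$. Together with \eqref{res}, this gives
\begin{equation}\label{udot}
\|w\dot u\|\lesssim\ell^{-1/2}+\ell\|w\dot N\| .
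\end{equation}

\emph{Step 3: iteration.} Suppose that \eqref{amp} holds for some $\alpha>1/2$. With $w'$ the weight at scale $3\ell$,
\[
|w\dot N|\le C|w'f|^2|w'\dot f|,\qquad\text{so}\qquad\|w\dot N\|\lesssim\ell^{-2\alpha}\|w'\dot u\| .
\]
Proposition \ref{onescale}, \eqref{low1} and the equations give $\|w\dot u\|\lesssim\ell$. Each use of \eqref{udot} improves this by the factor $\ell^{1-2\alpha}$, until we reach $\|w\dot u\|\lesssim\ell^{-1/2}$. Then \eqref{suph} gives
\[
\sup_t|u_j^h|\lesssim\ell^{1/2-2\alpha}\log\ell .
\]
By \eqref{lowsup}, the bound \eqref{amp} therefore holds with any exponent that is at most $1$ and less than $2\alpha-1/2$. Starting from $5/9$, we reach $\alpha=1$ in finitely many steps. The last display then proves the lemma.
\end{proof}

\section{The main theorem}\label{mainsec}

We can now give the precise form of \eqref{brief}.

\begin{theorem}\label{main}
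Assume Hypotheses \ref{H1} and \ref{H2}. There are constants $E_0,C>0$, depending only on $V$ and the law of the masses, such that the following holds for almost every realization. For every solution of \eqref{FPUT} with finitely supported data and $E\le E_0$, every $R>0$, and either choice of sign,
\[
\limsup_{t\to\infty}\ \sqrt t\sup_{\pm\tau_j\ge t-R\sqrt t}
\Big|\big(q_j(t),p_j(t)\big)-(\mp1,1)M_\pm H_t(t\mp\tau_j)\Big|\le Ce^RE^{3/2}.
\]
\end{theorem}

\begin{proof}
The reflection $(q_j,p_j,m_j,V(q))\mapsto(-q_{-j-1},p_{-j},m_{-j},V(-q))$ exchanges the two signs, so we treat the upper one. Given a large $t$, put $X=\lceil(C_0+4)t\rceil$ and let $\ell$ be the smallest scale. Then $\sqrt t\le\ell\le C\sqrt t$. At time $t$ the truncation changes the solution by at most $C_*e^{-t}$. For $j>X$, both the solution and the Gaussian are exponentially small in $t$, by \eqref{speed} and $\tau_j\ge j/2$. The remaining sites in the supremum satisfy $c\ell^2\le j\le X$ and $w_j(t)\ge e^{-R}$.

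On these sites, Lemma \ref{late} and \eqref{duh} give
\[
w_j(t)u_j(t)=\frac1{2\pi}\int e^{i\om t}(1-h)U_j^F\,d\om+o(1/\ell).
\]
Split $F$ into the two terms of \eqref{source}. By Proposition \ref{key} and the argument for \eqref{lowpt}, the nonlinear term contributes at most
\[
CE^{3/2}\ell\int_{|\om|\le2\om_c}|\la|\big(e^{-c\om^2\ell^2}+\ell^{-8/9}\big)\,d\om\le CE^{3/2}/\ell .
\]

For the data term, $F^r_k=\frac12(m_kp_k^0-q_k^0)+O(d|\la|)$, and $k$ ranges over a fixed finite set. By \eqref{green}, \eqref{R1} and \eqref{R2}, its contribution to $U_j^F$ is
\[
(-1,1)M_+e^{a\tau_j}e^{-\la\tau_j+\nu\la^2j}+o(1)\,e^{-c\om^2j},
\]
uniformly for $|\om|\le2\om_c$. The error integrates to $o(1/\ell)$. In the main term we may drop the factor $1-h$ at an exponentially small cost, and then use
\[
\frac1{2\pi}\int e^{\la(t-\tau_j)+\nu\la^2j}\,d\om=H_j(t-\tau_j).
\]
Dividing by $w_j(t)$, we arrive at
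\[
\big|u_j(t)-(-1,1)M_+H_j(t-\tau_j)\big|\le\big(Ce^RE^{3/2}+o(1)\big)t^{-1/2}.
\]
Almost surely $\tau_j/j\to1$. Hence $H_j(t-\tau_j)-H_t(t-\tau_j)=o(t^{-1/2})$ uniformly on these sites. Finally, $f_j$ is the first component of $u_{j+1}$ and $q_j=f_j+O(|f_j|^3)$. This proves the theorem.
\end{proof}

\begin{corollary}
In the setting of Theorem \ref{main} there is a constant $C'$ with the following property. If $|M_+|\ge C'E^{3/2}>0$, then for all large $t$,
\[
\sup_{\tau_j\ge t-\sqrt t}|q_j(t)|\asymp\frac{|M_+|}{\sqrt t},\qquad
\sum_{|\tau_j-t|\le\sqrt t}e_j(t)\asymp\frac{M_+^2}{\sqrt t},\qquad
\sum_jj^2e_j(t)\ge cM_+^2t^{3/2}.
\]
\end{corollary}

\begin{proof}
Take $R=1$. The window $|\tau_j-t|\le\sqrt t$ contains $\asymp\sqrt t$ sites. On each of them $j\asymp t$ and $H_t(t-\tau_j)\asymp t^{-1/2}$.
\end{proof}

\section{Spreading for general potentials}\label{gen}

We now drop Hypothesis \ref{H2} and the smallness of the data.

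\begin{theorem}\label{spread}
Assume Hypothesis \ref{H1} and let $V\in C^3$. The following holds for almost every realization. Let $(q,p)$ be a solution of \eqref{FPUT} that is bounded in $\ell^2$ for $t\ge0$, has finitely supported data, and has $\sum_jm_jp_j^0\ne0$. Then $\mathfrak m(t)=\sum_jj^2(q_j^2+p_j^2)$ satisfies
\[
\limsup_{t\to\infty}t^{-3/2}\mathfrak m(t)>0 .
\]
\end{theorem}

Boundedness in $\ell^2$ is automatic for small data. It holds for all data if $V(q)>0$ for $q\ne0$ and $V(q)\to\infty$ as $|q|\to\infty$.

\begin{proof}
We test against a solution of the linear lattice that leaves the origin symmetrically. Let $v_j=(\phi_{j-1},\psi_j)$ solve $v_{j+1}=T_j(\la)v_j$ on $\Z$, with $v_0=(0,1)$. Its entries are real polynomials in $\la$. For an integer $\ell$ define
\[
(\mathsf Q_j,\mathsf P_j)(t)=\frac\ell{\sqrt\pi}\int e^{\ell^2\la^2-\la t}\big(-\phi_j(\la),\psi_j(\la)\big)\,d\om,\qquad\la=a+i\om .
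\]
The integral does not depend on $a$. This pair solves \eqref{FPUT} with $V'(q)=q$. For fixed $j$, $(\mathsf Q_j,\mathsf P_j)(0)\to(0,1)$ as $\ell\to\infty$.

Since $\Ex m_j=1$, we have $\|\Ex\,T_j^*T_j\|\le e^{2a+C|\la|^2}$ for $a\ge0$, and the same bound holds for $T_j^{-1}$. Hence $e^{-(2a+C|\la|^2)|j|}|v_j|^2$ is a supermartingale in each direction. By the maximal inequality,
\[
\Ex\sup_je^{-(a+C|\la|^2)|j|}|v_j|\le C .
\]
Put $n=\lfloor c\ell^2\rfloor$ with $c$ small. We use this bound with $a=0$ and with $a=1/\ell$. We also use $|\phi_j|\le C|\la|(|j|+1)\max_{|k|\le|j|}|\psi_k|$ and Plancherel's theorem. They give random variables $R_\ell$, with $\Ex R_\ell\le C$, such that for $|j|\le n+1$ and $t\ge0$,
\begin{gather*}
|\mathsf Q_j|+|\mathsf P_j|+\ell|\dot{\mathsf Q}_j|\le R_\ell\min\big(1,e^{(|j|-t)/\ell}\big),\qquad
|\dot{\mathsf Q}_j|\le R_\ell\frac{|j|+1}{\ell^2},\\
\sum_{|j|\le n}\int(\mathsf Q_j^2+\mathsf P_j^2)\,dt\le R_\ell\ell^3 .
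\end{gather*}
By Fatou's lemma, almost surely $R_\ell$ is bounded along some sequence $\ell\to\infty$. We pass to this sequence. From here on, constants may depend on that bound and on the solution.

Suppose that $\mathfrak m(t)\le\varepsilon t^{3/2}$ for all large $t$. Then $\sum_{|j|\ge t/2}(q_j^2+p_j^2)\le4\varepsilon t^{-1/2}$ for all large $t$. Put $T=c\ell^2$, with $c$ so small that \eqref{speed} makes the solution exponentially small near $j=\pm n$ for $t\le T$. Define
\[
\Pi(t)=\sum_{|j|\le n}\big(\mathsf Q_jq_j+m_j\mathsf P_jp_j\big).
\]
Up to exponentially small boundary terms, $\dot\Pi=\sum_{|j|\le n}\dot{\mathsf Q}_j(q_j-V'(q_j))$, and $|q_j-V'(q_j)|\le Cq_j^2$. We bound $\int_0^T|\dot\Pi|\,dt$ in three pieces.
\begin{itemize}
\item The times $t\le\ell^{1.1}$ contribute at most $C\ell^{-2}\int_0^{\ell^{1.1}}(1+\sqrt{\mathfrak m})\,dt=o(1)$.
\item The region $t\ge\ell^{1.1}$, $|j|\le t/2$ contributes an exponentially small amount.
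\item The region $t\ge\ell^{1.1}$, $|j|\ge t/2$ contributes at most $C\ell^{-1}\int_0^T\varepsilon t^{-1/2}\,dt\le C\varepsilon$.
\end{itemize}
There is a time $t_*\in[T/2,T]$ with $\sum_{|j|\le n}(\mathsf Q_j^2+\mathsf P_j^2)(t_*)\le C\ell$. Splitting at $|j|=t_*/2$ gives $|\Pi(t_*)|\le C\sqrt\varepsilon+o(1)$. On the other hand $\Pi(0)\to\sum_jm_jp_j^0$. Therefore $|\sum_jm_jp_j^0|\le C(\varepsilon+\sqrt\varepsilon)$, with $C$ independent of $\varepsilon$. This is impossible for small $\varepsilon$.
\end{proof}

\section{What remains}\label{open}

\begin{enumerate}
\item Find the attenuation law for all time when $V'''(0)\ne0$. One expects a viscous Burgers wave, again of height $t^{-1/2}$. The source is then quadratic, and a quarter of a derivative no longer controls it. Heuristically there is a further obstacle. Radiation from the bulk could focus into a large pulse that overtakes the front, and conservation of energy does not seem to exclude this.
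\item Decide whether the rescaled front converges. The error $E^{3/2}$ in Theorem \ref{main} reflects the sound emitted by $\sum_jq_j^3$ in the bulk. Removing it appears to require information on the time averages of that quantity.
\item Prove an upper bound $t^{3/2+o(1)}$ for the second moment. Our estimates only see the part of the solution near the sound cone.
\item Remove the smallness of the energy from Theorem \ref{main}. A first step would be to show that an i.i.d.\ lattice carries no supersonic pulse of any amplitude.
\item Treat random springs, correlated masses and the transparent lattices of \cite{MW2} for all time. In the last case backscattering is much weaker, and solitary waves should dominate the front.
\end{enumerate}

\end{document}
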